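\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,fullpage,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cond}{\operatorname{cond}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\Sym}{\operatorname{Sym}}

\begin{document}

\title{Counting twists of curves with a rational point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Granville conjectured an asymptotic formula for the number of quadratic twists of a hyperelliptic curve that have a nontrivial rational point. We prove this formula for all hyperelliptic curves over $\F_q(t)$, provided that the characteristic is large in terms of the genus. It extends to twists by any group of automorphisms whose quotient map is a cover of the line with at least five branch points. For arbitrary curves of genus at least two and arbitrary groups we obtain a power saving.
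\end{abstract}
\maketitle

\section{Introduction}

In this paper we determine how many twists of a fixed curve of genus $g\geq 2$ over $K=\F_q(t)$ have a rational point. Our only assumption on $K$ is that its characteristic exceeds a constant depending on $g$. For a hyperelliptic curve $w^2=f(x)$, with $f\in K[x]$, we prove that
\[
\#\left\{ d\in K^\times/K^{\times 2} \;:\; \begin{array}{l} \deg \operatorname{disc}(K(\sqrt d)/K)\leq N, \\ dw^2=f(x)\text{ has a non-Weierstrass $K$-point}\end{array}\right\}\sim c'_N\, q^{N/(g+1)},
\]
where $c'_N$ is explicit, positive and periodic in $N$ (Corollary \ref{cor:Granville}). More generally, let $G$ be any nontrivial group of automorphisms of a curve $C$. If $C/G$ is a line and there are $n\geq 5$ branch points, we obtain an asymptotic formula of order $q^{2N/n}$ for the number of $G$-twists of conductor degree $N$ with a nontrivial point (Theorem \ref{thm:Main}). With no hypothesis on $C/G$, we show that this number is $O(q^{(\alpha+\varepsilon)N})$ for an explicit $\alpha\leq 5/6$, if the characteristic is large in terms of $g$ and $\varepsilon$ (Theorem \ref{thm:Upper}).

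Equations for the twist attached to a cocycle can be computed by the algorithms of Lombardo and Lorenzo Garc\'ia \cite{LL}. In several applications the next question is which of these twists have rational points. This is so for generalized Fermat equations \cite{PSS}, for counterexamples to the Hasse principle \cite{CW}, and for specializations of Galois covers \cite{KL}.

We recall what is known about this question, starting with hyperelliptic curves over $\mathbb{Q}$. Stewart and Top \cite{ST} found $\gg D^{1/(g+1)}/(\log D)^2$ squarefree integers $|d|\leq D$ whose twist has a non-Weierstrass point. Granville \cite[Conjecture 1.3]{Gra} conjectured that the true number is asymptotic to a constant times $D^{1/(g+1)}$. Assuming the $abc$ conjecture he proved the upper bound $D^{1/(g-1)+o(1)}$, and the asymptotic formula when $g$ is large and $f$ splits into linear factors. Barcau and Turcas \cite{BT} have recently proved the unconditional bound $O(D/(\log D)^\delta)$. For general groups, K\"onig and Legrand \cite[Question 1.1]{KL} ask whether the twists with a nontrivial point have density zero. They deduce this from $abc$ and Malle's conjecture when there are at least seven branch points; a geometric analogue over $\mathbb{C}$ is proved in \cite{DKLN}. Over $\F_q(t)$ the $abc$ inequality is a theorem, but it again only leads to the exponent $1/(g-1)$, which gives nothing in genus two. Lower bounds with exponent $1/(g+1)-\varepsilon$ were obtained for many constant curves by Li \cite{Li}. To our knowledge, the asymptotic formula was not previously known for all hyperelliptic curves of a given genus over any global field.

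The main difficulty lies in the points at which the form defining the branch locus takes a value with a very large square factor. Sieve methods do not reach these points, and a height inequality bounds their size but says too little about their number. We regard them as the $\F_q$-points of a variety. We bound its dimension by differentiating along the variety, and its degree by describing it through equations of bounded degree. Passing from a dimension count to a point count for large $q$ is a familiar idea (compare \cite{EV}). Here it is precise enough to make all these points negligible. This step is the reason for the hypothesis on the characteristic, and we prove nothing in small characteristic or over number fields.

The paper is organized as follows. In Section \ref{sect:Curves} we deal with inseparability and bound the height of a point in terms of the conductor of its twist. Section \ref{sect:Counting} contains the counting argument and the main theorems. In Section \ref{sect:Examples} we work out three examples.

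\subsection*{Notation}
We write $p$ for the characteristic of $K=\F_q(t)$, $K_s$ for a separable closure, and $A=\F_q[t]$. For a place $v$ of $K$ we set $|v|=q^{\deg v}$. A point $y\in\PP^1(K)$ is always written $y=(x:z)$ with $x,z\in A$ coprime, and its height is $h(y)=\max(\deg x,\deg z)$. There are $(q-q^{-1})q^{2k}$ points of height $k\geq 1$. Implied constants may depend on $q$, on $\varepsilon$, and on the curves and forms under consideration; any further dependence is shown by a subscript.

A \emph{$G$-curve} is a smooth, projective, geometrically connected curve $C/K$ of genus $g\geq2$, with a faithful action of a nontrivial finite \'etale $K$-group scheme $G$. Isomorphisms of $G$-curves are $G$-equivariant and defined over $K$. We assume throughout that $p>84(g-1)$. Then $|G|\leq 84(g-1)<p$ by \cite{Roq}.

\subsection{Twists and specializations}
Let $\pi:C\to Y=C/G$ be the quotient map and let $Y^\circ$ be the complement of the branch locus. We identify $\operatorname{H}^1(K,G)$ with the set of isomorphism classes of $G$-torsors over $K$. A torsor $\xi$ gives a twist $C_\xi$, whose $K$-points are the equivariant $K$-morphisms $\xi\to C$. We call such a point \emph{nontrivial} if it lies above $Y^\circ$. For $y\in Y^\circ(K)$ let $\xi(y)$ be the torsor $\pi^{-1}(y)$. Then $C_\xi$ has a nontrivial $K$-point if and only if $\xi=\xi(y)$ for some $y\in Y^\circ(K)$.

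\begin{definition}
Fix a finite set $S_0$ of places outside of which $G$ is unramified; if $G$ is constant we take $S_0=\emptyset$. For $\xi\in\operatorname{H}^1(K,G)$ let $\cond(\xi)$ be the sum of the degrees of the places $v\notin S_0$ at which $\xi$ is ramified. We set
\[
T(N)=\#\{\xi\in \operatorname{H}^1(K,G) : \cond(\xi)=N,\ C_\xi \text{ has a nontrivial $K$-point}\}.
\]
\end{definition}

If $G$ is generated by the hyperelliptic involution, then $\xi$ is a class $d\in K^\times/K^{\times2}$ and $\cond(\xi)$ is the degree of the discriminant of $K(\sqrt d)/K$.

\section{Curves with a group action}\label{sect:Curves}

Let $y_1,\dots,y_n$ be the geometric branch points of $\pi$ and $m_1,\dots,m_n\geq 2$ their ramification indices. The $y_i$ are separable over $K$, since $p\nmid |G|$. The divisor
\[
M=|G|\Big(K_Y+\sum_i(1-1/m_i)\,y_i\Big)
\]
has degree $2g-2$ and pulls back to $\omega^{\otimes|G|}$, where $\omega=\Omega^1_{C/K}$. We fix a Weil height $h_M$ on $Y$.

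Suppose for the moment that $Y=\PP^1$. Then $h_M=(2g-2)h+O(1)$, and
\begin{equation}\label{eq:Hyperbolic}
\sum_i (1-1/m_i)>2,\qquad 3\leq n\leq 2g+2 .
\end{equation}
Let $F_m\in A[X,Z]$ be a binary form with coprime coefficients that defines the branch points of index $m$. The product $F=\prod_m F_m$ is separable of degree $n$. Let $b$ be the largest degree of a coefficient of $F$. For $y=(x:z)\in Y^\circ(K)$ put $\mu_v(y)=\operatorname{ord}_vF(x,z)$ if $v$ is finite, and $\mu_\infty(y)=nh(y)+b-\deg F(x,z)$. Thus
\begin{equation}\label{eq:Product}
\sum_v\mu_v(y)\deg v=nh(y)+b.
\end{equation}
At every place, $\mu_v$ is the valuation of the form after both its coefficients and the coordinates of the point have been scaled to have minimal valuation zero. This defines $\mu_v\geq 0$ on all of $Y^\circ(K_v)$.

\begin{lemma}\label{lem:Inertia}
Suppose $Y=\PP^1$. There is a finite set $S\supseteq S_0\cup\{\infty\}$ such that, for $v\notin S$, the form $F$ is separable modulo $v$, and the fibre above $y\in Y^\circ(K_v)$ is ramified if and only if $\operatorname{ord}_vF_m(x,z)\not\equiv0 \pmod m$ for some $m$. Here $x,z$ are coprime and $v$-integral. Moreover, for every place $v$ the class of the fibre is a locally constant function on $Y^\circ(K_v)$.
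\end{lemma}

\begin{proof}
For almost all $v$ the map $\pi$ extends to a tame cover of the projective line over the local ring at $v$, branched along the \'etale divisor $F=0$. The first claim then follows from Abhyankar's lemma, as in \cite[Proposition 4.2]{Bec}. The second is Krasner's lemma.
\end{proof}

\subsection{Frobenius descent}
We return to an arbitrary quotient $Y$. The bundle $\Omega=\Omega^1_{C/\F_q}$ is an extension
\begin{equation}\label{eq:KS}
0\to \OO_C\,dt\to\Omega\to\omega\to0,
\end{equation}
whose class is the Kodaira--Spencer class of $C$.

Suppose that \eqref{eq:KS} splits. A splitting is a derivation $\partial$ of $\OO_C$ extending $d/dt$. Since $C$ has no nonzero vector fields, $\partial$ is unique and $\partial^p=0$. Hence the kernel of $\partial$ defines a model of $C$ over $K^p$. In other words, $C$ is the Frobenius twist of a curve $C^-/K$. Schemes of isomorphisms between curves of genus at least two are \'etale. It follows that $C^-$ is a $G$-curve, unique up to isomorphism, and that the relative Frobenius $\varphi:C^-\to C$ is equivariant. A point $P\in C(K_s)$ lies in $\varphi(C^-(K_s))$ exactly when $P^*\circ\partial=(d/dt)\circ P^*$. Equivalently, $P^*:\Omega\to K_s\,dt$ kills the summand $\omega$.

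The curve $C^-$ has the same ramification indices as $C$, and its quotient $Y^-$ has the same genus as $Y$. If $Y=\PP^1$, then $Y^-$ is a conic with a point over an extension of odd degree $p$, so $Y^-\cong\PP^1$.

\begin{definition}
The \emph{ancestors} of $C$ are the $G$-curves $C,C^-,(C^-)^-,\dots$, taken up to isomorphism, the sequence being continued as long as \eqref{eq:KS} splits. A point $y\in Y^\circ(K)$ is \emph{primitive} unless \eqref{eq:KS} splits and $y$ is the image of a point of $Y^-(K)$.
\end{definition}

If $y$ is the image of $y^-\in Y^-(K)$, then $\varphi$ induces an isomorphism $\xi(y^-)\cong\xi(y)$. If $y$ is primitive, no point above $y$ lies in $\varphi(C^-(K_s))$. Indeed, Frobenius is injective on points, so a preimage of $y$ in $Y^-(K_s)$ would be Galois invariant.

\begin{lemma}\label{lem:Ancestors}
A $G$-curve $C$ has finitely many ancestors. For all but finitely many $\xi$, the twist $C_\xi$ has a nontrivial $K$-point if and only if $\xi$ is the fibre above a primitive point for some ancestor of $C$.
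\end{lemma}

\begin{proof}
This is clear if the sequence of ancestors stops. Otherwise the coordinates of the moduli point of $C$ lie in $\bigcap_jK^{p^j}=\F_q$. So $C$ is isomorphic over $K_s$ to a curve $C_0$ defined over a finite field $\F_Q\supseteq\F_q$. Enlarge $Q$ until all isomorphisms between the conjugates of $C_0$, including all automorphisms, are defined over $\F_Q$. The $Q$-Frobenius of $C_0$ then descends to an equivariant, purely inseparable $K$-morphism $\Phi:C\to C$ of degree $Q$. By uniqueness of $C^-$, the sequence of ancestors is periodic.

A point $y\in Y^\circ(K)$ that does not come from a primitive point lies in $\Phi^j(Y(K))$ for every $j$. Since $\Phi^*\omega\cong\omega^{\otimes Q}$, there is a canonical height $\hat h=h_M+O(1)$ with $\hat h\circ\Phi=Q\hat h$. All the numbers $Q^{-j}\hat h(y)$ are then heights of points of $Y(K)$. By Northcott's theorem $\hat h(y)=0$, and there are only finitely many such $y$.
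\end{proof}

\subsection{Heights and conductors}
We need a linear height inequality whose slope does not depend on $p$. Sharper inequalities are due to Kim \cite{Kim}; see also \cite{KTV}. We include a proof of the weak form that we use. It rests on the ampleness of $\Omega$, an idea found in \cite{MD}. Let $\PP(\Omega)$ be the ruled surface of rank one quotients of $\Omega$.

\begin{lemma}\label{lem:Ample}
If \eqref{eq:KS} does not split, then $\OO(4g)\otimes\omega^{-1}$ is ample on $\PP(\Omega)$.
\end{lemma}

\begin{proof}
We work over $\overline K$. We claim that, for every finite map $\psi$ from a smooth curve to $C$, every invertible quotient of $\psi^*\Omega$ has degree at least $\frac12\deg\psi$.

If all Frobenius pullbacks of $\Omega$ are semistable, then so is $\psi^*\Omega$, and the claim holds because $\Omega$ has slope $g-1$. Otherwise let $j\geq0$ be minimal such that there is an exact sequence
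\[
0\to \mathcal L_1\to\Fr^{j*}\Omega\to \mathcal L_2\to0
\]
with $\mathcal L_1,\mathcal L_2$ invertible and $\deg \mathcal L_1>\deg \mathcal L_2$. If $j=0$, then $\deg \mathcal L_2\geq1$, because a quotient of degree at most zero would split \eqref{eq:KS}. If $j\geq1$, then by minimality $\mathcal L_1$ is not stable under the canonical connection. This gives a nonzero map $\mathcal L_1\to \mathcal L_2\otimes\omega$, whence $\deg \mathcal L_2\geq(p^j-1)(g-1)$. In both cases $\mathcal L_1$ and $\mathcal L_2$ have degree at least $p^j/2$. The claim follows on pulling back the given quotient by $\Fr^j$.

The claim says that $\OO(1)-\frac12\mathfrak f$ is nef, where $\mathfrak f$ is the class of a fibre. So $\OO(1)-c\,\mathfrak f$ is ample for every $c<\frac12$, and in particular for $c=(2g-2)/4g$.
\end{proof}

\begin{proposition}\label{prop:Height}
Every primitive $y\in Y^\circ(K)$ satisfies $h_M(y)\leq 4g|G|\cond(\xi(y))+O(1)$. In particular, if $Y=\PP^1$ then
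\[
h(y)\leq\kappa\cond(\xi(y))+O(1),\qquad \kappa=168g.
\]
\end{proposition}

\begin{proof}
Let $P$ be a point above $y$, let $L=K(P)$, and let $D$ be the smooth projective curve with function field $L$. Degrees on $D$ are taken over $\F_q$. The extension $L/K$ is separable of degree less than $p$, hence tame. Therefore
\begin{equation}\label{eq:Hurwitz}
\deg\Omega^1_D\leq[L:K]\big(\cond(\xi(y))+O(1)\big).
\end{equation}
Let $\mathcal C\to\PP^1_{\F_q}$ be a projective model of $C$ on which $\omega^{\otimes3}$ extends to a line bundle $\mathcal L$. Then $P$ extends to a map $D\to\mathcal C$, and
\[
h_M(y)=\frac{|G|\deg P^*\mathcal L}{3[L:K]}+O(1).
\]

There are integers $a\geq1$ and $1\leq e\leq4g$, and finitely many maps $\omega^{\otimes3a}\to\Sym^{3ae}\Omega$, all independent of $y$, such that one of the maps has nonzero pullback to $(L\,dt)^{\otimes 3ae}$ along $P$. If \eqref{eq:KS} does not split, we take $e=4g$ and use sections generating a power of the ample bundle of Lemma \ref{lem:Ample}. If it splits, we take $a=e=1$ and use the cube of the splitting $\omega\to\Omega$; its pullback is nonzero because $y$ is primitive.

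These maps extend to maps $\mathcal L^{\otimes a}\to \Sym^{3ae}\Omega^1_{\mathcal C/\F_q}$ with poles along a fixed sum of fibres. Pulling back to $D$ gives $a\deg P^*\mathcal L\leq3ae\deg\Omega^1_D+O([L:K])$. Together with \eqref{eq:Hurwitz} this proves the first assertion. The second follows from $|G|\leq84(g-1)$.
\end{proof}

\section{Counting twists with a rational point}\label{sect:Counting}

We first count the points at which a binary form has few distinct roots. This gives the upper bound directly. The asymptotic formula requires in addition a sieve and a study of the fibres of $y\mapsto\xi(y)$.

\subsection{Values of binary forms with few roots}
For a form with constant coefficients, the $abc$ inequality says that $F(x,z)$ has at least $(n-2)h(y)$ distinct roots when $x/z$ is not a $p$-th power. The next result controls the number of points that come close to this bound, and it allows nonconstant coefficients.

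\begin{proposition}\label{prop:Key}
Let $n\geq3$ and $\varepsilon>0$, and suppose that $p$ is sufficiently large in terms of $n$ and $\varepsilon$. Let $F\in A[X,Z]$ be a separable binary form of degree $n$. The number of $(x:z)\in\PP^1(K)$ of height $k$ such that $F(x,z)$ is nonzero and has at most $\rho$ distinct roots in $\overline{\F}_q$ is
\[
\ll q^{\max(\rho-(n-2)k,\,0)+\varepsilon k}.
\]
\end{proposition}

\begin{proof}
We use three forms of B\'ezout's inequality over $\overline\F_q$; see \cite[Lemma 2]{Hei} and \cite[Proposition 2.3]{HS}. The degrees of the irreducible components of a subset of $\mathbb A^r$ defined by equations of degree at most $d$ add up to at most $d^r$. A linear projection does not increase the degree of an irreducible variety. An irreducible affine variety $\mathcal Z$ has at most $\deg(\mathcal Z)\,q^{\dim \mathcal Z}$ points with coordinates in $\F_q$.

\smallskip
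\textbf{Step 1: the equations.}
We may assume that $k\geq1$ and that $\rho$ is an integer with $0\leq\rho\leq nk+O(1)$. Put $H=F(x,z)$. If $H$ has at most $\rho$ distinct roots, then its logarithmic derivative has at most $\rho$ poles, all simple. So there are $U,V\in A$, with $V$ monic of degree $\rho$ and $\deg U<\rho$, such that
\begin{equation}\label{eq:Log}
V\,\frac{dH}{dt}=U H .
\end{equation}
We view \eqref{eq:Log} as a system of equations of degree at most $n+1$ in the $2k+2+2\rho$ coefficients of $x,z,U,V$. Consider the open condition that $x,z$ are coprime, $\max(\deg x,\deg z)=k$, and $H\neq0$. Take an irreducible component of the solution set on which this condition holds somewhere, and let $\mathcal Z$ be the closure of its projection to the space of pairs $(x,z)$. The varieties $\mathcal Z$ obtained in this way contain all the pairs to be counted, and the sum of their degrees is $O((n+1)^{(2n+2)k})$. We shall prove that
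\begin{equation}\label{eq:Dim}
\dim \mathcal Z\leq\max(\rho-(n-2)k,0)+nk/p+O(1).
\end{equation}
This gives the proposition as soon as $p>n$, $\;n/p\leq\varepsilon/2$ and $(n+1)^{2n+2}\leq p^{\varepsilon/2}$.

\smallskip
\textbf{Step 2: derivations.}
Let $L=\overline\F_q(\mathcal Z)$. From now on $x,z\in L[t]$ is the generic pair and $H=F(x,z)$. Factor $H$ over $L$ as
\[
H=c\,H_1\prod_jP_j^{e_j}.
\]
Here $c\in L^\times$, the $P_j$ are the monic irreducible factors that are separable and have multiplicity $e_j$ prime to $p$, and the monic polynomial $H_1$ collects all other factors. Thus $H_1\in L[t^p]$. Equation \eqref{eq:Log} holds over an extension of $L$, and each root of each $P_j$ is a pole of the logarithmic derivative of $H$. Hence $\sum_j\deg P_j\leq\rho$.

The $\overline\F_q$-derivations of $L$ form an $L$-vector space of dimension $\dim \mathcal Z$. We let them act on $L[t]$ coefficient by coefficient, so that they kill $t$ and the coefficients of $F$. For any derivation $\delta$, the polynomial $\delta H_1$ lies in $L[t^p]$ and has degree less than $\deg H_1$. So the subspace
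\[
\mathcal D=\{\delta:\delta H_1=0\}
\]
has codimension at most $(\deg H_1)/p\leq nk/p+O(1)$. For $\delta\in\mathcal D$, both $H$ and $\delta H$ are divisible by
\[
E=H_1\prod_jP_j^{e_j-1},\qquad\text{and}\qquad \deg E\geq\deg H-\rho .
\]

\smallskip
\textbf{Step 3: the dimension of $\mathcal D$.}
For $\delta\in\mathcal D$ put $u=z\,\delta x-x\,\delta z$. Euler's identity gives
\[
F_X(x,z)\,u=z\,\delta H-nH\,\delta z,\qquad F_Z(x,z)\,u=nH\,\delta x-x\,\delta H .
\]
The right hand sides are divisible by $E$ and have degree at most $\deg H+k$. Since $F$ is separable and $p\nmid n$, the resultant $\Delta\in A$ of $F_X$ and $F_Z$ is nonzero. Both $\Delta X^{2n-3}$ and $\Delta Z^{2n-3}$ are combinations of $F_X$ and $F_Z$ whose coefficients are forms of degree $n-2$ over $A$. Therefore $\Delta x^{2n-3}u$ and $\Delta z^{2n-3}u$ are divisible by $E$ and have degree at most $\deg H+(n-1)k+O(1)$.

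Now $x$ and $z$ are coprime, and one of them has degree $k$. It follows that $E$ divides $\Delta u$ and that $\deg u\leq\deg H-(n-2)k+O(1)$. So $\delta\mapsto\Delta u/E$ is an $L$-linear map from $\mathcal D$ to the polynomials of degree at most $\rho-(n-2)k+O(1)$. If $u=0$, then $(\delta x,\delta z)$ is an $L$-multiple of $(x,z)$. As $\delta$ is determined by $(\delta x,\delta z)$, the kernel of our map has dimension at most one. This proves \eqref{eq:Dim}.
\end{proof}

\subsection{The upper bound}
If $Y\cong\PP^1$ we define
\[
\alpha=\max_{I\subsetneq\{1,\dots,n\}}\ \frac{2-\sum_{i\in I}(1-1/m_i)}{n-|I|},
\]
and otherwise we set $\alpha=0$. We always have $\alpha\leq5/6$. Indeed, the fraction is at most $2/3$ if $n-|I|\geq3$, and at most $3/4$ if $n-|I|=2$. If $n-|I|=1$, then by \eqref{eq:Hyperbolic} either $|I|\geq3$, or $|I|=2$ and the two ramification indices are not both $2$. The fraction is then at most $2-\frac12-\frac23=\frac56$.

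\begin{theorem}\label{thm:Upper}
Let $g\geq2$ and $\varepsilon>0$, and suppose that $p$ is sufficiently large in terms of $g$ and $\varepsilon$. For every $G$-curve of genus $g$ over $K$ we have $T(N)\ll q^{(\alpha+\varepsilon)N}$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:Ancestors} it suffices to bound, for each ancestor, the number of primitive $y$ with $\cond(\xi(y))=N$. If $Y$ has positive genus, this number is bounded by a power of $N+2$, by Proposition \ref{prop:Height} and the Mordell--Weil theorem. If $Y$ is a conic without points, there is nothing to prove.

Let $Y=\PP^1$ and $h(y)=k\geq1$. Put $n_m=\deg F_m$, and let $N_m$ be the total degree of the places $v\notin S$ with $\operatorname{ord}_vF_m(x,z)\not\equiv0\pmod m$. Then $N_m\leq n_mk+O(1)$, and $\sum_mN_m\leq N$ by Lemma \ref{lem:Inertia}. The polynomial $F_m(x,z)$ has at most $N_m+(n_mk-N_m)/m+O(1)$ distinct roots. For a branch point $y_i$ of index $m$ put $\theta_i=\min(1,N_m/(n_mk))$. Then $k\sum_i\theta_i\leq N$, and the number $\rho$ of distinct roots of $F(x,z)$ satisfies
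\[
\rho-(n-2)k\leq k\Big(2-\sum_i(1-\theta_i)(1-1/m_i)\Big)+O(1).
\]
The expression in parentheses is at most $\alpha\sum_i\theta_i$. Indeed, this inequality is affine in $(\theta_i)\in[0,1]^n$, and at the vertices of the cube it holds by \eqref{eq:Hyperbolic} and the definition of $\alpha$. Hence $\rho-(n-2)k\leq\alpha N+O(1)$. We now apply Proposition \ref{prop:Key} with $\varepsilon/\kappa$ in place of $\varepsilon$, and sum over $k\leq\kappa N+O(1)$.
\end{proof}

This answers the function field version of the question of K\"onig and Legrand, with twists ordered by conductor, for every group and any number of branch points.

\begin{corollary}\label{cor:Density}
Suppose that $G$ is constant and $p$ is sufficiently large in terms of $g$. Among the $\xi\in\operatorname{H}^1(K,G)$ with $\cond(\xi)\leq N$, the proportion for which $C_\xi$ has a nontrivial $K$-point is $O(q^{-N/7})$.
\end{corollary}

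\begin{proof}
Choose a subgroup of $G$ of prime order $\ell$. If $\deg v$ is a multiple of the order of $q$ modulo $\ell(q-1)$, then $\ell$ divides $(|v|-1)/(q-1)$. By class field theory there is then a cyclic extension of degree $\ell$ ramified exactly at $v$. So there are $\gg q^N/N$ classes with $\cond(\xi)\leq N$. Now apply Theorem \ref{thm:Upper} with $\varepsilon=1/50$.
\end{proof}

\subsection{The asymptotic formula}
From now on $Y=\PP^1$ and $n\geq5$. We take $\varepsilon=1/(\kappa n)$ and assume that $p$ is large enough for Proposition \ref{prop:Key}. Since $n\leq2g+2$, this is a condition of the form $p\geq p_0(g)$.

For $y\in Y^\circ(K_v)$ let $e_v(y)=1$ if $v\notin S_0$ and the fibre above $y$ is ramified, and let $e_v(y)=0$ otherwise. Put
\[
\lambda_v=(\mu_v-e_v)\deg v,\qquad \Lambda=\sum_v\lambda_v,\qquad s=\sum_{v\,:\,\mu_v\geq2}\mu_v\deg v .
\]
By Lemma \ref{lem:Inertia}, $\lambda_v=0$ whenever $v\notin S$ and $\mu_v\leq1$. Together with \eqref{eq:Product} this gives, for $y\in Y^\circ(K)$,
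\begin{equation}\label{eq:Cond}
\cond(\xi(y))=nh(y)+b-\Lambda(y),\qquad -O(1)\leq\Lambda(y)\leq s(y)+O(1).
\end{equation}

\subsubsection{Points with a large powerful part}

\begin{lemma}\label{lem:Tail}
For $\sigma\leq4k$, the number of $y\in Y^\circ(K)$ with $h(y)=k$ and $s(y)=\sigma$ is $O(q^{2k-9\sigma/20})$. The number with $h(y)=k$ and $s(y)>4k$ is $O(q^{\varepsilon k})$.
\end{lemma}

\begin{proof}
By \eqref{eq:Product}, the polynomial $F(x,z)$ has at most $nk+b-s(y)/2$ distinct roots. Proposition \ref{prop:Key} therefore gives the second claim. For $2k<\sigma\leq4k$ it gives the bound $O(q^{2k-\sigma/2+\varepsilon k})$, which suffices because $\varepsilon\leq1/10$.

Let $\sigma\leq2k$, and fix the divisor $\mathfrak d=\sum_{\mu_v\geq2}\mu_v\,v$, which has degree $\sigma$. Since $F$ is separable, at each place $v$ in the support of $\mathfrak d$ the point $y$ lies in one of at most $n$ residue classes modulo $v^{\mu_v}$. For $v\in S$ the exponent may have to be lowered by a bounded amount.

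Fix one class at each place. The pairs $(x,z)$ of sections of $\OO(k)$ that satisfy these linear congruences are the sections of a bundle $\OO(a)\oplus\OO(a')$ on $\PP^1_{\F_q}$, with $a\geq a'$ and $a+a'=2k-\sigma+O(1)$. If $a'\geq0$ there are $O(q^{2k-\sigma})$ sections. If $a'<0$ they define at most one point of $\PP^1(K)$. In either case there are $O(q^{2k-\sigma})$ points $y$.

Finally, the sum of $n^{\#\operatorname{supp}\mathfrak d}$ over all possible $\mathfrak d$ is at most the coefficient of $\tau^\sigma$ in
\[
\prod_v\Big(1+\frac{n\,\tau^{2\deg v}}{1-\tau^{\deg v}}\Big).
\]
The product converges for $|\tau|<q^{-1/2}$, so this coefficient is $O(q^{11\sigma/20})$.
\end{proof}

\begin{corollary}\label{cor:Tail}
For $R\geq0$, the number of primitive $y$ with $\cond(\xi(y))=N$ and $s(y)>R$ is $O(q^{2N/n-R/20}+q^{N/n})$.
\end{corollary}

\begin{proof}
If $s(y)=\sigma$, then $h(y)\leq(N+\sigma)/n+O(1)$ by \eqref{eq:Cond}. Since $n\geq5$, the points with $s(y)\leq4h(y)$ contribute
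\[
\ll\sum_{\sigma>R}q^{2(N+\sigma)/n-9\sigma/20}\ll q^{2N/n-R/20}.
\]
The other points have height at most $\kappa N+O(1)$ by Proposition \ref{prop:Height}. They contribute $O(q^{\varepsilon\kappa N})=O(q^{N/n})$.
\end{proof}

\subsubsection{Counting points by conductor}
Let $\nu_v$ be the probability measure on $\PP^1(K_v)$ that gives equal mass to the residue classes modulo each power of $v$, and let $\nu=\prod_v\nu_v$. We have $\nu_v(\mu_v\geq j)\ll|v|^{-j}$, so $s$ and $\Lambda$ are finite almost everywhere. Define
\[
\gamma_N(C)=(q-q^{-1})\sum_{j\equiv b-N\ (\mathrm{mod}\ n)}q^{2(j-b)/n}\,\nu(\Lambda=j).
\]
This depends only on $N$ modulo $n$, and
\begin{equation}\label{eq:Euler}
\sum_{N\bmod n}\gamma_N(C)=(q-q^{-1})\,q^{-2b/n}\prod_v\int q^{2\lambda_v/n}\,d\nu_v .
\end{equation}
Each factor is finite and positive, and equals $1+O(|v|^{4/n-2})$. As $n\geq5$, the product converges to a positive number.

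\begin{proposition}\label{prop:Points}
The number of primitive $y$ with $\cond(\xi(y))=N$ is $(\gamma_N(C)+o(1))\,q^{2N/n}$ as $N\to\infty$.
\end{proposition}

\begin{proof}
Fix $R$ and $j$. We claim that, among the points of height $k$, the proportion that are primitive and satisfy $s\leq R$ and $\Lambda=j$ tends to $\nu(s\leq R,\Lambda=j)$ as $k\to\infty$.

Only $O(q^{2k/p})$ points of height $k$ are not primitive, so we may ignore that condition. Take $R'$ larger than the degrees of the places in $S$, and truncate the sums defining $s$ and $\Lambda$ to the places of degree at most $R'$. By Lemma \ref{lem:Inertia}, the truncated conditions define an open and closed subset of $\prod_{\deg v\leq R'}\PP^1(K_v)$. The points of height $k$ equidistribute in this product, so the claim holds for the truncated conditions. Truncation only affects points with $\mu_v\geq2$ at some place of degree greater than $R'$. These have $s>2R'$, so by Lemma \ref{lem:Tail} they make up a proportion $O(q^{-9R'/10})+o(1)$. Their $\nu$-measure is $O(q^{-R'})$. Letting $R'\to\infty$ proves the claim.

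By \eqref{eq:Cond}, a point with $\cond(\xi(y))=N$ and $\Lambda(y)=j$ has height $(N-b+j)/n$, and only finitely many $j$ occur when $s\leq R$. So the primitive points with $s\leq R$ number
\[
q^{2N/n}\Big((q-q^{-1})\sum_{j\equiv b-N}q^{2(j-b)/n}\,\nu(s\leq R,\Lambda=j)+o_R(1)\Big).
\]
We conclude by Corollary \ref{cor:Tail} and monotone convergence, letting $R\to\infty$.
\end{proof}

\subsubsection{Points that give the same twist}
We use the following theorem of Vermeulen \cite[Theorem 1.1]{Ver}: a $K$-irreducible curve of degree $d$ in $\PP^2_K$ has $O_{d}(q^{2k/d})$ rational points of logarithmic height at most $k$, with a constant that does not depend on the curve. The next lemma follows by cutting with planes, as in \cite{BDW} and \cite{HB}.

\begin{lemma}\label{lem:Surface}
A smooth surface $\Sigma\subset\PP^3_K$ of degree $n\geq5$ contains finitely many geometric lines. It has $O(q^{11k/6})$ rational points of height at most $k$ outside them.
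\end{lemma}

\begin{proof}
By adjunction, an integral plane curve of degree $d$ on $\Sigma_{\overline K}$ has self-intersection $d(d+1-n)$. This is negative for $d\leq3$. Curves of negative self-intersection do not move, so $\Sigma$ contains only finitely many plane curves of degree at most $3$. Outside the lines, these carry $O(q^k)$ points of height at most $k$.

By linear algebra over $\F_q$, every point of height at most $k$ lies on a plane whose coefficients are polynomials of degree at most $\lceil k/3\rceil$. There are $O(q^{4k/3})$ such planes. Dropping a suitable coordinate identifies each of them with $\PP^2$ without increasing heights. So a $K$-irreducible component of degree at least $4$ of a plane section carries $O(q^{k/2})$ of our points, uniformly in the plane. The total is $O(q^{4k/3+k/2})$.
\end{proof}

\begin{proposition}\label{prop:Fibres}
Let $C$ and $C'$ be $G$-curves, each with quotient $\PP^1$ and with $n\geq5$ branch points, and mark with a prime the objects attached to $C'$. Fix $R$. Call $y\in Y^\circ(K)$ \emph{exceptional} if $s(y)\leq R$ and there is $y'\in Y'^\circ(K)$ such that
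\begin{enumerate}[(a)]
\item $s'(y')\leq R$ and $\xi'(y')=\xi(y)$;
\item no isomorphism of $G$-curves $C\to C'$ induces a map that sends $y$ to $y'$.
\end{enumerate}
Then there are $O_R(q^{11k/6})$ exceptional points of height $k$.
\end{proposition}

\begin{proof}
Let $y=(x:z)$ and $y'=(x':z')$ be as in the statement, with $h(y)=k$. At a place $v\notin S\cup S'$ of degree greater than $R$, both $\mu_v(y)$ and $\mu'_v(y')$ are $0$ or $1$. By Lemma \ref{lem:Inertia} each of them is $1$ exactly when $\xi(y)$ is ramified at $v$, so they are equal. At the finitely many other places they are bounded in terms of $R$. Hence $h(y')=k+O_R(1)$ by \eqref{eq:Product}, and
\[
F(x,z)=c\,F'(x',z'),
\]
where $c$ lies in a finite subset of $K^\times$ depending on $R$. For each $c$ this equation defines a surface in $\PP^3$. It is smooth, because $F$ and $F'$ are separable and $p\nmid n$. By Lemma \ref{lem:Surface} it remains to consider the points $(x:z:x':z')$ on one of finitely many lines.

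Consider a line that accounts for more than one $y$. It is then defined over $K$, and it is the graph of a linear map $\beta:(x,z)\mapsto(x',z')$ with $F=c\,F'\circ\beta$. Since $F$ is separable, $\beta$ is invertible. It induces an isomorphism $Y^\circ\to Y'^\circ$, and $y'=\beta(y)$. Let $\mathcal I\to Y^\circ$ be the finite \'etale scheme of isomorphisms between the $G$-torsors $C|_{Y^\circ}$ and $\beta^*(C'|_{Y'^\circ})$. By (a), $y$ lifts to $\mathcal I(K)$. By (b), $\mathcal I\to Y^\circ$ has no section, so each of its components has degree at least $2$.

A component with a $K$-point is geometrically connected. Its completion is smooth, since its degree is at most $|G|<p$. If it has genus zero, it has $O(q^k)$ rational points above points of height $k$. If it has positive genus, the number of such points grows polynomially in $k$, by the Mordell--Weil theorem.
\end{proof}

\subsubsection{From points to twists}
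Let $\Gamma(C)$ be the finite group of automorphisms of $Y$ induced by automorphisms of the $G$-curve $C$. We can now prove the main result.

\begin{theorem}\label{thm:Main}
For every $g\geq2$ there is a constant $p_0(g)$ with the following property. Let $K=\F_q(t)$ have characteristic $p\geq p_0(g)$. Let $C/K$ be a $G$-curve of genus $g$ such that $C/G\cong\PP^1$ and the quotient map has $n\geq5$ geometric branch points. Then, as $N\to\infty$,
\[
T(N)=(c_N+o(1))\,q^{2N/n},\qquad c_N=\sum_{C'}\frac{\gamma_N(C')}{|\Gamma(C')|},
\]
where $C'$ runs over the ancestors of $C$. The numbers $c_N\geq0$ depend only on $N$ modulo $n$, and they are not all zero. If the Kodaira--Spencer class of $C$ is nonzero, the sum has the single term $C'=C$.
\end{theorem}

\begin{proof}
Let $\mathcal P$ be the disjoint union, over the ancestors $C'$, of the sets of primitive points $y$ with $\cond(\xi(y))=N$. By Lemma \ref{lem:Ancestors}, for large $N$ the number $T(N)$ is the size of the image of $\mathcal P$ under $y\mapsto\xi(y)$. Each group $\Gamma(C')$ acts on the corresponding part of $\mathcal P$ and preserves $\xi(y)$.

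Fix $R$. We remove from $\mathcal P$ the orbit of every point that has $s>R$, or has nontrivial stabilizer, or is exceptional with respect to some ancestor. Points with $s\leq R$ have height $N/n+O_R(1)$ by \eqref{eq:Cond}. So by Corollary \ref{cor:Tail} and Proposition \ref{prop:Fibres} we have removed
\[
O(q^{2N/n-R/20})+O_R(q^{11N/(6n)})
\]
points. On the remaining set the actions are free, and the fibres of $y\mapsto\xi(y)$ are exactly the orbits. Proposition \ref{prop:Points} now gives
\[
\limsup_{N\to\infty}\big|q^{-2N/n}\,T(N)-c_N\big|\ll q^{-R/20},
\]
and we let $R\to\infty$. The $c_N$ are not all zero by \eqref{eq:Euler}.
\end{proof}

\begin{remark}
The constant $p_0(g)$ is effective: the conditions stated after \eqref{eq:Dim} allow $\log p_0(g)=O(g^3\log g)$. It does not depend on the coefficients of $C$.
\end{remark}

\begin{corollary}\label{cor:Granville}
Let $p\geq p_0(g)$, and let $f\in K[x]$ be separable of degree $2g+1$ or $2g+2$. Consider the classes $d\in K^\times/K^{\times2}$ for which the discriminant of $K(\sqrt d)/K$ has degree at most $N$, and the smooth projective curves $C_d:dw^2=f(x)$.
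\begin{enumerate}[(a)]
\item The number of $d$ for which $C_d$ has a non-Weierstrass $K$-point is asymptotic to $c'_Nq^{N/(g+1)}$, where
\[
c'_N=\sum_{j\geq0}c_{N-j}\,q^{-j/(g+1)}>0
\]
depends only on $N$ modulo $2g+2$.
\item Suppose that $C_1$ has no $K$-rational Weierstrass point. Among the $d$ for which $C_d$ has points everywhere locally, all but a proportion $O(Nq^{-Ng/(g+1)})$ give counterexamples to the Hasse principle.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (a) follows by summing Theorem \ref{thm:Main}, with $n=2g+2$. For part (b) it is then enough to find $\gg q^N/N$ locally soluble twists. Replacing $C_1$ by a twist changes the degrees of the discriminants by $O(1)$, so we may assume $C_1(K)\neq\emptyset$. Enlarge $S$ to contain the places of bad reduction and those with $|v|\leq4g^2$.

Let $d$ be a monic irreducible polynomial of even degree, not in $S$, which is a square at every place of $S$ and modulo which $F$ has a root. By quadratic reciprocity and Chebotarev's theorem there are $\gg q^N/N$ such $d$ of degree at most $N$. At a place of $S$ we have $C_d\cong C_1$. At the place $d$ there is a Weierstrass point, by Hensel's lemma. At any other place $C_d$ has good reduction, and it has a point by the Weil bound.
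\end{proof}

\section{Examples}\label{sect:Examples}
In this section we make the constants and exponents explicit in three cases. The characteristic is always assumed to be large.

\subsection{Example 1}
Let $q=p\equiv1\pmod4$, and let $C$ be the curve $w^2=x^8+14x^4+1$ studied in \cite[\S4.3]{LL}, with $G$ generated by the hyperelliptic involution. Here $n=8$ and $b=0$. Since $C$ is defined over $\F_p$, it is its own only ancestor. The substitutions $x\mapsto ix$ and $x\mapsto(x+1)/(x-1)$ multiply the octic form by the squares $1$ and $16$. They generate the full stabilizer $S_4$ of its roots, so $|\Gamma(C)|=24$.

At every place $\lambda_v=2\lfloor\mu_v/2\rfloor\deg v$. If the octic has $r_v$ roots in the residue field of $v$, then $\nu_v(\mu_v\geq j)=r_v|v|^{1-j}/(|v|+1)$ for $j\geq1$. We obtain $T(N)=(c_N+o(1))q^{N/4}$, where $c_N=0$ for odd $N$ and
\[
c_0+c_2+c_4+c_6=\frac{q-q^{-1}}{24}\prod_v\left(1+\frac{r_v\,(|v|^{1/2}-1)}{|v|\,(|v|+1)\,(1-|v|^{-3/2})}\right).
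\]

\subsection{Example 2}
The sum over ancestors has no counterpart over $\mathbb Q$, and it cannot be omitted. Let $q=p^2$ and $f\in\F_q[x]$, and let $\bar f$ be the conjugate of $f$ over $\F_p$. Suppose that the hyperelliptic curves $C:w^2=f(x)$ and $\bar C:w^2=\bar f(x)$ are not geometrically isomorphic. They are then the two ancestors of $C$. Concretely, a solution of $dw^2=\bar f(x)$ gives the solution
\[
d\,\big(d^{(p-1)/2}w^p\big)^2=f(x^p).
\]
Conjugating the constants of $K$ shows that $\gamma_N(\bar C)=\gamma_N(C)$ and $|\Gamma(\bar C)|=|\Gamma(C)|$. Hence $c_N=2\gamma_N(C)/|\Gamma(C)|$, which is twice the contribution of the primitive points of $C$.

\subsection{Example 3}
We end with two covers that have three branch points. Let $q\equiv1\pmod7$, and let $C$ be the Klein quartic with $G=\operatorname{PSL}_2(\F_7)$. The ramification indices are $(2,3,7)$, so $\alpha=5/6$. By Corollary \ref{cor:Density}, almost all twists of the Klein quartic over $K$ have no nontrivial point.

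Now let $C$ be the Fermat curve of degree $m\geq4$, with $G$ the group of order $m^2$ of diagonal automorphisms. The twists are the curves $a_0x_0^m+a_1x_1^m+a_2x_2^m=0$. The ramification indices are $(m,m,m)$, so $\alpha=2/3$. Thus only $O(q^{(2/3+\varepsilon)N})$ classes of conductor degree $N$ give an equation with a solution in $K$ satisfying $x_0x_1x_2\neq0$.

\end{document}
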